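# Optimal Gate Counts for Approximating Unitary Matrices with Applications to Givens Factorizations

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper determines, up to constant factors, the number of gates needed to approximate an arbitrary $n$-qubit unitary in operator norm. With arbitrary two-qubit gates and error $\varepsilon$, the answer is $4^n\min\{1,\log(1/\varepsilon)/n\}$, and no ancillas are needed. At constant error this improves on exact synthesis by a factor of $n$ and matches the counting bound that goes back to Knill (1995). With Clifford+T gates on $w$ qubits, the answer is $4^n\log(1/\varepsilon)/\min\{n,\log w\}$, unless $\varepsilon$ is doubly exponentially small. The construction estimates the matrix logarithm of the target by a random product of rank-one rotations, each specified by two bits per coordinate. The same method shows that $\Theta(d^2/\log d)$ Givens rotations are necessary and sufficient to approximate every rotation of $\mathbb R^d$ to constant error.

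## 1 Introduction

The worst-case circuit size of a Boolean function on $n$ bits is of order $2^n/n$. The lower bound is Shannon's counting argument, and the matching construction is due to Lupanov (1958). This paper proves the corresponding statement for the approximation of unitary matrices by quantum circuits.

A common approach to approximating a unitary begins with an exact factorization. Exact synthesis takes $O(4^n)$ two-qubit gates (Vartiainen et al., 2004; Shende et al., 2006), which is optimal by a dimension count (Shende et al., 2004). However, a dimension count does not apply once an error is allowed. The counting method of Knill (1995) then gives only $\Omega(4^n/n)$ gates at constant error. For a finite gate set without ancillas, counting gives $\Omega(4^n/\log n)$ (cf. Nielsen and Chuang, 2000, Section 4.5.4), whereas rounding each gate of an exact factorization gives $O(n4^n)$.

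For quantum states, Rosenthal (2024) obtained the optimal size $O(2^n\log(1/\varepsilon)/n)$ using ancillas. A unitary can be written as a product of $2^n$ reflections about states (Kliuchnikov, 2013). Their errors add up, however, so each state must be prepared to exponentially small error and the total remains of order $4^n$. Other proposals reduce the number of non-Clifford gates (Low et al., 2024; Gosset et al., 2024; Tan, 2025), which is a different cost from the total size. To our knowledge, no previous construction approximates every unitary to constant error with $o(4^n)$ gates.

The method developed here uses factors that are individually crude but have the correct mean, so that their errors cancel in operator norm. Each factor is built from a diagonal matrix, which we implement with $O(2^n/n)$ gates by storing many bits in each rotation angle. Table 1 summarizes the results.

| Model | Previous upper bound | Order proved here |
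|---|---|---|
| Arbitrary two-qubit gates | $O(4^n)$ | $\Theta(4^n/n)$ |
| Finite gate set, no ancillas | $O(n4^n)$ | $\Theta(4^n/\log n)$ |
| Finite gate set, ancillas allowed | $O(4^n)$ | $\Theta(4^n/n)$ |
| Givens rotations in $\mathbb R^d$ | $O(d^2)$ | $\Theta(d^2/\log d)$ |

*Table 1: Worst-case gate counts at constant error. Our finite gate set is Clifford+T.*

## 2 Methodology

Throughout, $\|\cdot\|$ is the operator norm, $\log$ has base two, and $0<\varepsilon\le 1/2$. All implied constants are absolute.

### 2.1 Circuit models

Let $N=2^n$. A circuit $V$ on $w\ge n$ qubits *$\varepsilon$-approximates* $U\in\mathrm U(N)$ if, for some real $\phi$,
$$\|V(\psi\otimes|0\rangle)-e^{i\phi}(U\psi)\otimes|0\rangle\|\le\varepsilon\quad\text{for all unit }\psi\in\mathbb C^N .$$
Global phases are therefore free. Gates may act on any pair of qubits.

Let $g_{\rm any}(n,w,\varepsilon)$ be the least number of arbitrary one- and two-qubit gates that suffices for every $U$. Define $g_{\rm CT}(n,w,\varepsilon)$ in the same way for the Hadamard, $S$, $T$ and CNOT gates, counting all of them.

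We call CNOT and one-qubit gates *elementary*, and use three known facts. None of them requires ancillas.

- **(F1)** Every $k$-qubit unitary is a product of $O(4^k)$ elementary gates, and every diagonal one of $O(2^k)$ (Vartiainen et al., 2004; Shende et al., 2006).
- **(F2)** Multiplying one basis state of $k$ qubits by a phase takes $O(k^2)$ elementary gates (Barenco et al., 1995, Corollary 7.6).
- **(F3)** Every one-qubit unitary is within $\delta\le1/2$, up to phase, of a product of $O(\log(1/\delta))$ Clifford+T gates (Selinger, 2015). The Toffoli gate is an exact product of $O(1)$ such gates.

### 2.2 Tangent space refinement

Given a current approximation $V$ of $U$, we form the residual $V^{-1}U$ and approximate its logarithm to a fixed relative accuracy. Correcting residuals is familiar from the Solovay–Kitaev algorithm (Dawson and Nielsen, 2006). A *generator* means a skew-Hermitian matrix for $\mathrm U(N)$ and a real skew-symmetric matrix for $\mathrm{SO}(d)$.

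**Lemma 1**: Suppose that every generator $A$ is a sum of at most six generators $A_j$ with $\sum_j\|A_j\|\le15\|A\|$ and the following property. Whenever $t>0$ and $t\|A_j\|\le1$, the matrix $e^{tA_j}$ is within $t\|A_j\|/120$ of a circuit of cost at most $B$. Then every group element is within $\varepsilon$ of a circuit of cost $O(B\log(1/\varepsilon))$.

A proof is provided in Supporting Information A.

### 2.3 Random products of rank-one rotations

In this subsection $N\ge2$ is arbitrary. Fix an ordering of the coordinates of $\mathbb C^N$. Let $\gamma_1,\dots,\gamma_N$ be vectors with entries of modulus one such that
$$\gamma_a(b)=1\ \text{ for } b<a,\qquad \gamma_a(a)=i. \tag{1}$$
We call the set $\mathcal V$ of entrywise products $\prod_a\gamma_a^{k_a}$, with $k_a\in\{0,1,2,3\}$, a *triangular family*. The simplest example is $\{\pm1,\pm i\}^N$. The entries $\gamma_a(b)$ with $b>a$ are unrestricted, and this freedom will allow small circuits.

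**Lemma 2**: Let $\mathcal V$ be a triangular family, and let $H$ be Hermitian with zero diagonal and $\|H\|\le1$. With $\kappa=1/(4e)$, there is a random $v\in\mathcal V$ such that
$$E(vv^*)=I+\kappa H,\qquad E\exp(|x^*v|^2/16)\le2\quad\text{whenever }\|x\|\le1. \tag{2}$$

We multiply independent rotations about such vectors.

**Proposition 1**: There is an absolute integer $M$ with the following property. Let $\mathcal V$ and $H$ be as in Lemma 2, and put $L=MN$. Then there are real $\theta,\phi$ and $v_1,\dots,v_L\in\mathcal V$ such that
$$\Big\|e^{i\phi}\prod_{j=1}^L\exp\big(i\theta\, v_jv_j^*/N\big)-e^{iH}\Big\|\le\frac{\|H\|}{120}. \tag{3}$$

Both proofs are given in Supporting Information B. The first adapts the entrywise preprocessing of Krivine (1979). The second uses a random product formula in the sense of Campbell (2019), with the martingale decomposition of Chen et al. (2021). General matrix concentration inequalities would lose a factor $\log N$ in $L$, which is the entire saving we seek. The moment bound in (2) avoids this loss.

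### 2.4 Triangular families with small circuits

It remains to choose $\mathcal V$ so that its members are inexpensive. We give one choice for each gate set.

**Lemma 3**: For $n\ge3$ there is a triangular family $\mathcal V\subset\mathbb C^{2^n}$ such that every $\mathrm{Diag}(v)$, $v\in\mathcal V$, is an exact product of $O(2^n/n)$ elementary gates on $n$ qubits.

**Lemma 4**: For all sufficiently large $n$ there is a triangular family $\mathcal V\subset\mathbb C^{2^n}$ with the following property. For $w\ge n$ and $v\in\mathcal V$, the matrix $\mathrm{Diag}(v)\otimes I$ on $w$ qubits is an exact product of $O(2^n/\min\{n,\log w\})$ Clifford+T gates and $O(n^22^{2n/3})$ further elementary gates.

Lemma 3 uses a version of the coin-weighing matrices of Lindström (1965). Lemma 4 combines Lupanov's tabulation of small functions with the borrowed-bit technique of Barenco et al. (1995). Related uses of borrowed bits appear in Low et al. (2024). The constructions are given in Supporting Information C.

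## 3 Gate counts

**Theorem 1**: For all $n\ge2$, $w\ge n$ and $0<\varepsilon\le1/2$,
$$g_{\rm any}(n,w,\varepsilon)=\Theta\Big(4^n\min\Big\{1,\frac{\log(1/\varepsilon)}{n}\Big\}\Big).$$
The upper bound uses only elementary gates and no ancillas.

**Theorem 2**: For all $n\ge2$, $w\ge n$ and $2^{-2^{n/4}}\le\varepsilon\le1/2$,
$$g_{\rm CT}(n,w,\varepsilon)=\Theta\Big(\frac{4^n\log(1/\varepsilon)}{\min\{n,\log w\}}\Big).$$

The lower bounds follow from the usual counting argument, given in Supporting Information E.

**Proof of the upper bounds**: Bounded values of $n$ are covered by (F1) and (F3), so assume that $n$ is large. Let $F$ be the tensor product of $n$ Hadamard gates.

For Hermitian $H$, let $\Delta$ be its diagonal part and put $\tau=\operatorname{tr}(H)/N$. Write
$$H=(H-\Delta)+\tau I+FH'F,\qquad H'=F(\Delta-\tau I)F.$$
Both $H-\Delta$ and $H'$ have zero diagonal, so Proposition 1 applies to them after scaling. The middle term produces only a global phase. The norms of the three terms sum to at most $5\|H\|$.

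With $D=\mathrm{Diag}(v)$, each factor in (3) is
$$\exp(i\theta vv^*/N)=D\,F\,\exp(i\theta|0\rangle\langle0|)\,F\,D^*.$$
By (F2) and Lemma 1, every $U$ is therefore within $\varepsilon/2$, up to phase, of a circuit made of

- $O(2^n\log(1/\varepsilon))$ matrices $\mathrm{Diag}(v)^{\pm1}$ with $v\in\mathcal V$, and
- $O(n^22^n\log(1/\varepsilon))$ elementary gates.

With the family of Lemma 3, the total is $O(4^n\log(1/\varepsilon)/n)$ elementary gates. Together with the exact bound in (F1), this proves the upper bound in Theorem 1.

With the family of Lemma 4, the circuit has the number of Clifford+T gates claimed in Theorem 2, plus $G=O(n^22^{5n/3}\log(1/\varepsilon))$ elementary gates. By (F3), each of the latter can be approximated within $\varepsilon/(2G)$ using $O(n+\log(1/\varepsilon))=O(2^{n/4})$ gates. This adds
$$O\big(n^22^{23n/12}\log(1/\varepsilon)\big)=O\big(4^n\log(1/\varepsilon)/n\big)$$
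gates, and the total error is at most $\varepsilon$. ∎

## 4 Givens factorizations

A Givens rotation is a rotation of $\mathbb R^d$ in the plane of two coordinates. The QR algorithm writes every element of $\mathrm{SO}(d)$ as a product of at most $d(d-1)/2$ of them. Frerix and Bruna (2019) showed that $o(d^2/\log d)$ rotations cannot approximate most orthogonal matrices to a small fixed error. Their lower bound has the correct order.

Let $g_{\rm Giv}(d,\varepsilon)$ be the least $g$ such that every element of $\mathrm{SO}(d)$ is within $\varepsilon$ of a product of at most $g$ Givens rotations.

**Theorem 3**: For all $d\ge2$ and $0<\varepsilon\le1/2$,
$$g_{\rm Giv}(d,\varepsilon)=\Theta\Big(d^2\min\Big\{1,\frac{\log(1/\varepsilon)}{\log d}\Big\}\Big).$$

The upper bound implements a batch of order $\log d$ factors of (3) with $O(d)$ rotations. It does so by merging coordinates with equal patterns, as Patel et al. (2008) did for linear maps over $\mathbb F_2$. Details are provided in Supporting Information D.

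## 5 Discussion

We have shown that the counting bounds for approximate synthesis are attained up to constant factors. With arbitrary two-qubit gates, ancillas do not change the order of the worst-case size. With Clifford+T gates and constant error, they reduce it by a factor of order $n/\log n$.

The results have several limitations. The constants are very large, and we do not propose the circuits for practical use or identify the optimal leading constants. Theorem 2 does not cover errors below $2^{-2^{n/4}}$. Finally, the circuits assume that any two qubits can interact, and we have not studied their depth.

# Supporting Information

## Appendix A: Refinement

**Proof of Lemma 1**: Every group element $R$ has a logarithm $A$ that is a generator with $a=\|A\|\le\pi$. Since $|e^{i\lambda}-1|\ge2|\lambda|/\pi$ on $[-\pi,\pi]$, we also have $a\le(\pi/2)\|R-I\|$.

For generators $X,Y$, the standard splitting estimate gives
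$$\|e^{X+Y}-e^Xe^Y\|\le\tfrac12\|XY-YX\|\le\|X\|\|Y\|.$$
Hence, with $K=3000$,
$$\Big\|e^A-\Big(\prod_je^{A_j/K}\Big)^K\Big\|\le\frac{(15a)^2}{2K}\le\frac a8 .$$

Each $\|A_j\|/K$ is less than one. Replacing every factor by its circuit adds an error of at most $15a/120=a/8$. We obtain a circuit $V$ of cost at most $6KB$ with $\|V^{-1}R-I\|\le a/4$.

The residual $V^{-1}R$ therefore has a logarithm of norm at most $a/2$. After $k$ repetitions the error is at most $\pi2^{-k}$, which proves the lemma. ∎

## Appendix B: Random products

### Proof of Lemma 2

We first construct a bounded vector with the required correlations. Write $H=A+iB$ with $A,B$ real, and put
$$R=\begin{pmatrix}A&-B\\B&A\end{pmatrix}.$$
This matrix is symmetric, has zero diagonal, and satisfies $\|R\|=\|H\|\le1$. Define $K_{ab}=\operatorname{arcsinh}(R_{ab}/2)$.

The $k$th entrywise power of $R$ is a submatrix of $R^{\otimes k}$, so its norm is at most one. The Taylor coefficients of $\operatorname{arcsinh}$ equal those of $\arcsin$ up to sign. It follows that $\|K\|\le\arcsin(1/2)<1$.

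Let $g$ be a centered Gaussian vector with covariance $I+K$. Its coordinates have unit variance, and for $a\ne b$,
$$E(\sin g_a\sin g_b)=\tfrac12\big(e^{-1+K_{ab}}-e^{-1-K_{ab}}\big)=\frac{R_{ab}}{2e}.$$
Set $\xi_a=(\sin g_a+i\sin g_{N+a})/2$ for $a\le N$. Then
$$|\xi_a|\le1/\sqrt2,\qquad E(\xi_a\bar\xi_b)=\frac{2A_{ab}+2iB_{ab}}{8e}=\kappa H_{ab}\quad(a\neq b).$$

Next we round $\xi$ to $v=\prod_a\gamma_a^{k_a}$, choosing $k_1,\dots,k_N$ in order. By (1),
$$v_a=i^{k_a}\prod_{b<a}\gamma_b(a)^{k_b}.$$
Given the earlier choices, the four possible values of $v_a$ form a square inscribed in the unit circle. Its convex hull contains the disc of radius $1/\sqrt2$. We can therefore choose $k_a$ at random so that
$$E(v_a\mid\xi,k_1,\dots,k_{a-1})=\xi_a.$$
Consequently $E(v_a\bar v_b\mid\xi)=\xi_a\bar\xi_b$ for $a\ne b$. Since $|v_a|=1$, the first assertion in (2) follows.

For the second assertion, let $\|x\|\le1$. The variable $\operatorname{Re}(x^*\xi)$ has mean zero. It is a $1/\sqrt2$-Lipschitz function of a standard Gaussian vector, because $\|I+K\|\le2$. Gaussian concentration (Boucheron et al., 2013, Theorem 5.5) gives
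$$E e^{\lambda\operatorname{Re}(x^*\xi)}\le e^{\lambda^2/4}.$$
Given $\xi$, the variable $\operatorname{Re}(x^*(v-\xi))$ is a sum of martingale differences, the $a$th of which lies in an interval of length $2|x_a|$. Hoeffding's lemma bounds its conditional moment generating function by $e^{\lambda^2/2}$. Thus $X=\operatorname{Re}(x^*v)$ satisfies $Ee^{\lambda X}\le e^{\lambda^2}$ for all real $\lambda$.

With an independent standard normal $Z$,
$$Ee^{X^2/8}=Ee^{ZX/2}\le Ee^{Z^2/4}=\sqrt2.$$
The imaginary part obeys the same bound, and the Cauchy–Schwarz inequality completes the proof. ∎

### Proof of Proposition 1

Let $h=\|H\|$. We may assume $h>0$ and $M\ge256$. Draw $v_1,\dots,v_L$ independently from Lemma 2 applied to $H/h$. Put
$$P_j=\frac{v_jv_j^*}{N},\qquad Q=EP_j=\frac{I+\kappa H/h}{N},\qquad\theta=\frac{h}{\kappa M},\qquad z=e^{i\theta}-1 .$$
Each $P_j$ is an orthogonal projection, so $T_j=e^{i\theta P_j}=I+zP_j$. Its mean $\bar T=I+zQ$ is a contraction.

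*Bias.* Since $\|Q\|\le2/N$ and $N\ge2$,
$$\|\bar T-e^{i\theta Q}\|\le|z-i\theta|\,\|Q\|+\tfrac12\theta^2\|Q\|^2\le2\theta^2/N .$$
We have $L\theta Q=(h/\kappa)I+H$, and therefore
$$\|\bar T^L-e^{ih/\kappa}e^{iH}\|\le2M\theta^2\le\frac{2h}{\kappa^2M}. \tag{4}$$

*Fluctuation.* Write
$$W=T_L\cdots T_1-\bar T^L=\sum_{j=1}^L\bar T^{L-j}(T_j-\bar T)T_{j-1}\cdots T_1 .$$
Fix unit vectors $x,y$. Put $x_j=T_{j-1}\cdots T_1x$ and $y_j=(\bar T^*)^{L-j}y$. Both have norm at most one and are determined by $v_1,\dots,v_{j-1}$. Let $E_j$ denote conditional expectation given these vectors. Then
$$\operatorname{Re}(y^*Wx)=\frac\theta N\sum_j(Y_j-E_jY_j),\qquad Y_j=\operatorname{Re}\Big(\frac z\theta\,(y_j^*v_j)(v_j^*x_j)\Big).$$

As $|z|\le\theta$, we have $|Y_j|\le(|y_j^*v_j|^2+|v_j^*x_j|^2)/2$. By (2) and convexity, $E_je^{|Y_j|/16}\le2$. Expanding the exponential gives, for $0\le\lambda\le1/16$,
$$E_je^{\lambda Y_j}\le1+\lambda E_jY_j+(16\lambda)^2E_je^{|Y_j|/16}\le\exp(\lambda E_jY_j+512\lambda^2).$$
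Taking $\lambda=M^{-1/2}$ and applying Markov's inequality yields
$$P\big(\operatorname{Re}(y^*Wx)>521\,\theta\sqrt M\big)\le e^{-521N+512N}=e^{-9N}.$$

The unit sphere of $\mathbb C^N$ has a $1/4$-net with at most $9^{2N}$ points. The norm $\|W\|$ is at most twice the maximum of $\operatorname{Re}(y^*Wx)$ over pairs of net points. Since $9^{4N}e^{-9N}<1$, with positive probability
$$\|W\|\le1042\,\theta\sqrt M=\frac{1042\,h}{\kappa\sqrt M}. \tag{5}$$
For a sufficiently large absolute $M$, the bounds (4) and (5) sum to at most $h/120$. This proves (3) with $\phi=-h/\kappa$. ∎

## Appendix C: Diagonal circuits

### Storing many bits in each angle

**Lemma 5**: For each integer $R\ge2$ there are a matrix $G\in\{0,\pm1\}^{R\times C}$ with $C=O(R/\log R)$ and vectors $\alpha^{(1)},\dots,\alpha^{(R)}\in\mathbb R^C$ such that
$$(G\alpha^{(a)})_a=\pi/2,\qquad(G\alpha^{(a)})_b\in2\pi\mathbb Z\quad(b<a).$$

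**Proof**: Index the columns by $s\in\{0,1\}^p$. Index the rows by pairs $(S,j)$ with $S\subseteq\{1,\dots,p\}$ and $0\le j\le|S|/2$. Let $T$ consist of the $2j$ smallest elements of $S$, and set
$$G_{(S,j),s}=\prod_{l\in T}s_l\prod_{l\in S\setminus T}(-1)^{s_l},\qquad\chi_S(s)=\prod_{l\in S}(-1)^{s_l}.$$
Summing one coordinate at a time gives
$$(G\chi_S)_{(S',j')}=0\ \text{ if }S\not\subseteq S',\qquad(G\chi_S)_{(S,j')}=2^{p-2j'}.$$

List the sets in order of nondecreasing size, and list the rows of each set by increasing $j$. Take $\alpha^{(S,j)}=(\pi/2)2^{2j-p}\chi_S$. An earlier row with $S'\ne S$ gives zero. The row $(S,j')$ gives $(\pi/2)4^{j-j'}$, which equals $\pi/2$ for $j'=j$ and lies in $2\pi\mathbb Z$ for $j'<j$.

There are at least $\sum_S|S|/2=p2^{p-2}$ rows. Choose the least $p$ with $p2^{p-2}\ge R$ and keep the first $R$ rows. Then $C=2^p=O(R/\log R)$. ∎

**Proof of Lemma 3**: Put $r=\lfloor n/3\rfloor$ and $k=n-r$. Write a basis state as $(z,u)\in\{0,1\}^r\times\{0,1\}^k$. Take $G$ from Lemma 5 with $R=2^r$, indexing its rows by $z$. Consider the diagonal matrices with entries $e^{i\varphi(z,u)}$, where
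$$\varphi(z,u)=\sum_{c=1}^CG_{zc}\,\alpha_c(u) \tag{6}$$
and the $\alpha_c$ are arbitrary real functions. These matrices form a group.

Order the basis states first by $u$ and then by $z$. For the state $(a,u_0)$, choose $\alpha(u_0)=\alpha^{(a)}$ and $\alpha(u)=0$ otherwise. The resulting vector satisfies (1), so the group contains a triangular family.

It remains to implement (6). The matrix $G$ is the average of two sign matrices, so (6) is a sum of $2C=O(2^r/n)$ terms of the form $(-1)^{f(z)}\alpha(u)$ with $f$ Boolean. It suffices to implement each term with $O(2^k)$ gates.

Grouping the Fourier expansion of $\alpha$ by its largest index gives
$$\alpha(u)=\beta_0+\sum_{j=1}^k(-1)^{u_j}\beta_j(u_1,\dots,u_{j-1}).$$
By (F1), the $j$th summand costs $O(2^j)$ gates. Conjugating it by the map $u_j\mapsto u_j\oplus f(z)$ multiplies its angle by $(-1)^{f(z)}$. That map is a diagonal matrix on $r+1$ qubits conjugated by a Hadamard gate, so it costs $O(2^r)$ gates. The term $(-1)^{f(z)}\beta_0$ also costs $O(2^r)$.

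The total is $O(2^k+k2^r)=O(2^k)$, since $r\le k/2$. ∎

### Tables in borrowed bits

A *borrowed* bit may have any initial value and must be returned to that value.

**Lemma 6**: Let $f:\{0,1\}^m\to\{0,1\}$, and let $s$ be an integer with $4\le s\le2^{m/2}$. With $m+1+s$ borrowed bits, the operation $q\mapsto q\oplus f(z)$ takes $O(2^m/\log s)$ NOT, CNOT and Toffoli gates.

**Proof**: First consider
$$\Phi=\bigoplus_{S\subseteq\{1,\dots,l\}}y_S\prod_{j\in S}c_j,$$
where each coefficient $y_S$ is a constant or a bit. Using separate bits $e_0,\dots,e_l$, we define a circuit $P_l(\Phi)$ that adds $\Phi$ to $e_l$ and alters only those bits.

For $l=0$, one gate suffices. Otherwise write $\Phi=\Phi_0\oplus c_l\Phi_1$, and perform these steps:

1. Add $e_{l-1}$ to $e_l$, run $P_{l-1}(\Phi_0)$, and add $e_{l-1}$ to $e_l$ again.
2. Add $c_le_{l-1}$ to $e_l$, run $P_{l-1}(\Phi_1)$, and add $c_le_{l-1}$ to $e_l$ again.

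By induction, $P_l(\Phi)$ has at most $5\cdot2^l-4$ gates. Now add $e_l$ to $q$, run $P_l(\Phi)$, add $e_l$ to $q$ again, and run $P_l(\Phi)^{-1}$. This adds $\Phi$ to $q$ and restores every other bit, using $O(2^l)$ gates.

Let $t$ be the largest integer with $2^{2^t}\le s$, so that $\frac12\log s<2^t\le m/2$. Split $z=(a,c)$ with $a\in\{0,1\}^t$, and write
$$f(a,c)=\bigoplus_Sh_S(a)\prod_{j\in S}c_j.$$
Assign a borrowed bit $y_h$ to every Boolean function $h$ of $a$. By the preceding construction, adding $h(a)$ to $y_h$ for all $h$ costs $O(s2^t)=O(2^m/m)$ gates. Adding $\Phi=\bigoplus_Sy_{h_S}\prod_{j\in S}c_j$ to $q$ costs $O(2^{m-t})$ gates.

Add $\Phi$ to $q$, update the table, add $\Phi$ again, and undo the update. The initial table values cancel, and $q$ changes by exactly $f$. ∎

**Proof of Lemma 4**: Put $m=\lfloor n/3\rfloor$ and $J=2^{n-m}$. Write a basis state as $(z,u)$ with $z\in\{0,1\}^m$. List the values of $u$ as $u^1,\dots,u^J$ so that consecutive values differ in one bit. Order the states first by this list and then by $z$.

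For $j<J$, let $\gamma_{(z,j)}$ equal $i$ at $(z,u^j)$, equal $-i$ at $(z,u^{j+1})$, and equal one elsewhere. Let $\gamma_{(z,J)}$ equal $i$ at $(z,u^J)$ and one elsewhere. These vectors satisfy (1).

Fix $j<J$, and let $q$ be the bit in which $u^j$ and $u^{j+1}$ differ. Let $\Lambda$ multiply the states with $u=u^j$ by $i$, and let $X_f$ add $f(z)$ to $q$. Then
$$\prod_{z:\,f(z)=1}\mathrm{Diag}(\gamma_{(z,j)})=\Lambda X_f\Lambda^{-1}X_f .$$
Three products of this form realize any exponents in $\{0,1,2,3\}$ for this $j$.

To implement $X_f$, borrow the other bits of $u$ and the ancillas. Lemma 6 applies with
$$s=\min\{\lfloor2^{m/2}\rfloor,\;w-2m-2\}.$$
Since $w-2m-2\ge w/3-2$, we have $\log s=\Theta(\min\{n,\log w\})$ for large $n$. All the maps $X_f$ together take $O(J2^m/\log s)=O(2^n/\log s)$ Clifford+T gates.

The remaining operations are $O(J)$ copies of $\Lambda^{\pm1}$ and at most $2^m$ single-state phases for $j=J$. By (F2), they cost $O(n^22^{2n/3})$ elementary gates. ∎

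## Appendix D: Givens rotations

**Proof of the upper bound in Theorem 3**: The QR algorithm gives $O(d^2)$, so it suffices to prove $O(d^2\log(1/\varepsilon)/\log d)$ for large $d$. Eliminating at most three columns exactly takes $O(d)$ rotations. We may therefore assume that $4$ divides $d$.

Let $J_1,J_2,J_3$ denote left multiplication by the three quaternion units on $\mathbb R^d=\mathbb H^{d/4}$. For a real skew-symmetric $A$, put
$$A_l=\tfrac12(A+J_lAJ_l^{-1})\quad(l=1,2,3),\qquad A_0=\tfrac14\Big(A+\sum_{l=1}^3J_lAJ_l^{-1}\Big).$$
Then $A=(A_1-2A_0)+A_2+A_3$. These three terms commute with $J_1,J_2,J_3$ respectively, and their norms sum to at most $5\|A\|$.

Each $J_l$ is a signed permutation. It identifies $\mathbb R^d$ with $\mathbb C^N$, $N=d/2$, by pairing coordinates, and the corresponding term becomes skew-Hermitian. Split each term into its diagonal and off-diagonal parts. This gives six generators whose norms sum to at most $15\|A\|$.

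A diagonal unitary, including a global phase, takes $N$ Givens rotations. For an off-diagonal part, apply Proposition 1 with $\mathcal V=\{\pm1,\pm i\}^N$. Divide the factors into batches of at most $b=\lfloor\frac14\log N\rfloor$ consecutive factors.

Within a batch, partition the $N$ complex coordinates according to the values that the vectors $v_j$ take on them. There are at most $4^b\le\sqrt N$ classes. A product $W$ of at most $N$ two-coordinate unitaries sends the normalized indicator of each class to a coordinate vector. Each of these unitaries lies in a copy of $\mathrm{SO}(4)$, so it costs at most six Givens rotations.

Every $v_j$ in the batch is constant on the classes. Hence all the vectors $Wv_j$ are supported on a common set of at most $\sqrt N$ coordinates. After conjugation by $W$, the whole batch acts only on those coordinates and costs $O(N)$ rotations by the QR algorithm.

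Each batch thus costs $O(N)$, and there are $O(N/\log N)$ batches. Lemma 1 applies with $B=O(d^2/\log d)$. ∎

## Appendix E: Lower bounds

**Lemma 7**: Fix a square matrix $V$ and $0<\rho<1$. For Haar distributed $U\in\mathrm U(N)$, the probability that $\|U-e^{i\phi}V\|\le\rho$ for some $\phi$ is at most $\rho^{N(N-1)}$. For Haar distributed $U\in\mathrm{SO}(d)$ and real $V$, the probability that $\|U-V\|\le\rho$ is at most $\rho^{d(d-1)/2}$.

**Proof**: On either event, each column of $U$ is within $\rho$ of the line spanned by the corresponding column of $V$. Given the preceding columns, each column except the last is uniform on the unit sphere of a subspace of dimension $k\ge2$. Projecting the line onto this subspace cannot increase the distance. If the projection is zero, the event is impossible.

Otherwise, the squared distance to the projected line has the $\mathrm{Beta}(k-1,1)$ law in the complex case. It is therefore at most $\rho^2$ with probability $\rho^{2(k-1)}$.

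In the real case the law is $\mathrm{Beta}((k-1)/2,1/2)$. This stochastically dominates $\mathrm{Beta}((k-1)/2,1)$, because the ratio of the densities is increasing. The probability is therefore at most $\rho^{k-1}$. Multiplying over $k$ proves both claims. ∎

**Proof of the lower bounds in Theorems 1–3**: Suppose that $g$ gates suffice for every target. Clearly $g\ge1$. Put $\rho=3\varepsilon/2\le3/4$, so that $\log(1/\rho)=\Theta(\log(1/\varepsilon))$. We pad shorter circuits with identity gates. In the qubit models we apply Lemma 7 to the block $(I\otimes\langle0|)V(I\otimes|0\rangle)$ of a circuit $V$.

For Theorem 1, we may assume $g\le4^n$. After relabeling ancillas, a circuit acts on the first $n+2g$ qubits at most. Replace each gate by a point of an $\varepsilon/(2g)$-net of $\mathrm U(4)$, which can be chosen with at most $(6g/\varepsilon)^{32}$ points. This leaves $2^{O(g(n+\log(1/\varepsilon)))}$ circuits, and every unitary is within $\rho$ of one of their blocks up to phase. Lemma 7 gives
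$$g\,(n+\log(1/\varepsilon))=\Omega\big(4^n\log(1/\varepsilon)\big),$$
which is the required bound.

For Theorem 2, we may assume $g\le4^n2^{n/4}$. Only $\min\{w,n+2g\}$ qubits are relevant, so there are $2^{O(g\min\{\log w,n\})}$ circuits. Lemma 7 gives
$$g\min\{\log w,n\}=\Omega\big(4^n\log(1/\varepsilon)\big).$$

For Theorem 3, we may assume $g\le d^2$. Rounding each angle to within $\varepsilon/(2g)$ leaves $2^{O(g\log(d/\varepsilon))}$ products. Lemma 7 gives
$$g\log(d/\varepsilon)=\Omega\big(d^2\log(1/\varepsilon)\big).$$
This completes the proofs. ∎
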